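# Expanding bistable fronts on lattices and in periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of compactly supported invading solutions of the discrete Allen–Cahn equation and, more generally, of periodic bistable equations on $\mathbb Z^d$ or $\mathbb R^d$. In almost every direction, and without any convexity assumption, the solution converges to a single front with an explicit logarithmic delay and a limiting phase. At a nondegenerate corner of a planar Wulff shape the delay coefficient triples. If the Wulff shape is differentiable, every limit profile is $0$, $1$ or a planar pulsating front. This answers a question of Guo, Hamel and Rossi in the strongly bistable case.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, let $X=\mathbb Z^d$ or $\mathbb R^d$, and let $\Lambda\subset X$ be a lattice of rank $d$. "Periodic" means $\Lambda$-periodic. We study
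$$u_t=\mathcal Lu+f(x,u),\qquad x\in X.\tag{1}$$
On $\mathbb Z^d$ we take $\mathcal Lu(x)=\sum_k a_k(x)(u(x+k)-u(x))$. Here $k$ runs over a finite set containing $\pm e_1,\dots,\pm e_d$, and the $a_k$ are positive and periodic. On $\mathbb R^d$ we take $\mathcal L=a_{ij}\partial_{ij}+b_i\partial_i$, uniformly elliptic with smooth periodic coefficients. We assume:

**(H1)** $f$ is smooth and periodic in $x$, with $f(x,0)=f(x,1)=0$, $f_u(x,0)<0$ and $f_u(x,1)<0$.

**(H2)** For every unit vector $n$ there is a front with speed $c(n)>0$. This means an entire solution $U(c(n)t-n\cdot x,x)\in(0,1)$, with $U$ periodic in its second variable and with uniform limits $U(-\infty,\cdot)=0$, $U(+\infty,\cdot)=1$.

For the discrete Allen–Cahn equation, fronts exist in all directions [15]. There (H2) says only that $1$ is the invading state and that no direction is pinned.

Throughout, $u$ is a solution with compactly supported datum $0\le u_0\le1$ which *invades*, that is, $u(t,\cdot)\to1$ locally uniformly. Data close to $1$ on a large ball invade (§4).

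### 1.2 Previous results

For $u_t=\Delta u+f(u)$, the front lies at radius $ct-\frac{d-1}{c}\log t$ plus an angle-dependent limiting shift. See Uchiyama [22], and Roquejoffre and Roussier-Michon [18]. Matano, Mori and Nara [16] treat a homogeneous anisotropic PDE with convex anisotropy.

On $\mathbb Z^2$, the stability results of Hoffman, Hupkes and Van Vleck [9, 10] and of Jukić and Hupkes [12, 13] concern nearly planar fronts. The travelling corners of [11] are also nearly flat. In [13], understanding the expansion of localized data, whose behaviour near corners is described as subtle, is named as a main long-term goal.

In periodic media the invaded region is known to be a Wulff shape up to an error $o(t)$ (Weinberger [23], Rossi [19]). This shape can have corners [6]. Guo, Hamel and Rossi [8] proved that fronts appear along *some* sequences of times and points. They asked whether fronts, $0$ and $1$ are the *only* limits when the Wulff shape is differentiable, and the question is repeated in the 2026 survey [20]. A logarithmic correction is known for periodic KPP equations [21], where the linearization at $0$ governs the motion. I know of none for bistable lattice or heterogeneous equations with $d\ge2$.

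### 1.3 New results

Write $r=|x|$ and $\hat x=x/r$. Put $H(p)=|p|\,c(p/|p|)$, and write the fronts as
$$U(H(p)t-p\cdot x,\,x;\,p),\qquad U(0,0;p)=\tfrac12 .$$
We show in §2 that $H$ and $U$ are smooth in $p\neq0$. Define
$$\Sigma=\{H=1\},\qquad \rho(x)=\max_{p\in\Sigma}p\cdot x,\qquad \mathcal W=\{\rho\le1\}.$$
The set $\mathcal W$ is the Wulff shape. A *maximizer* for $x$ is a point $p\in\Sigma$ with $p\cdot x=\rho(x)$. It is *nondegenerate* if $D^2H(p)$ is positive definite on $x^\perp$. A direction is *regular* if it has exactly one maximizer and that maximizer is nondegenerate.

The cell problem (7) below defines a symmetric matrix $A(p)$. In regular directions put
$$\kappa(x)=\rho(x)\,A(\nabla\rho(x)):D^2\rho(x).\tag{2}$$
This function is homogeneous of degree $0$.

**Theorem 1 (almost every direction).** *The regular directions form an open set of full measure, on which $\kappa$ is smooth and positive. There is a continuous function $\sigma_\infty$ on this set such that*
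$$\sup_{t\ge0}\Big|u(t,x)-U\big(t-\rho(x)-\kappa(x)\log r-\sigma_\infty(\hat x),\,x;\,\nabla\rho(x)\big)\Big|\longrightarrow0$$
*as $r\to\infty$, uniformly for $\hat x$ in compact sets of regular directions.*

Rational and irrational directions are treated alike. If every direction is regular, this describes $u(t,\cdot)$ uniformly on $X$ as $t\to\infty$.

Now let $d=2$, and suppose that $e$ has exactly two maximizers $p_0,p_1$, both nondegenerate. Then $\mathcal W$ has a corner in direction $e$. Near $e$ we have $\rho=\max(\rho_0,\rho_1)$, where $\rho_i$ is the smooth branch obtained by continuing $p_i$. Define $\kappa_i$ from $\rho_i$ by (2), and set
$$\alpha_i=2\kappa_i(e),\qquad T_i=\rho_i+(\kappa_i+\alpha_i)\log r,$$
$$T_*=T_i-\alpha_i\log(1+|T_1-T_0|)\quad\text{where }T_i\ge T_{1-i}.$$

**Theorem 2 (corners).** *There is a conic neighbourhood of $e$ with the following property. For every $\varepsilon>0$ there is $C$ such that, in this cone and for $r\ge C$,*
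$$u(t,x)\le\varepsilon\ \text{ if }t\le T_*(x)-C,\qquad u(t,x)\ge1-\varepsilon\ \text{ if }t\ge T_*(x)+C.$$

Let $\bar\kappa=\max_i\kappa_i(e)$. On the corner ray the delay $T_*-\rho$ equals $3\bar\kappa\log r$ if $\kappa_0(e)=\kappa_1(e)$. Otherwise it equals $3\bar\kappa\log r-2\bar\kappa\log\log r+O(1)$. The factor $3$ is analogous to the $3/2$ in Bramson's correction [3].

**Theorem 3 (the question of [8]).** *Suppose that $\partial\mathcal W$ is everywhere differentiable. If $t_n\to\infty$ and $k_n\in\Lambda$, then every locally uniform limit of $u(t_n+t,k_n+x)$ is $0$, $1$, or a time translate of a front.*

No nondegeneracy is assumed here. The setting of [8] also includes ignition nonlinearities and less regular coefficients, which we do not treat.

**Theorem 4 (all directions).**

*(a) There are $C,\nu>0$ such that for $r\ge C$,*
$$u(t,x)\le Ce^{\nu(t-\rho(x))}+2\rho(x)^{-2},\qquad u(t,x)\ge1-Cr^{-1/2}\ \text{ if }t\ge\rho(x)+C\sqrt r .$$
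*In particular, the level sets lie within $O(\sqrt t)$ of $t\,\partial\mathcal W$.*

*(b) If $e$ has a degenerate maximizer, the delay is not logarithmic. For every $M$, $u(\rho(x)+M\log r,x)\to0$ as $x\to\infty$ at bounded distance from the ray $\mathbb R_+e$.*

The proofs use sliding [2], Fife–McLeod corrections [4], and correctors for curved fronts in the spirit of [1, 10, 12]. The exponential transformation in §5 is inspired by [12, 14], and §7 adapts Newman's argument for the straightness of geodesics [17].

## 2. Planar fronts

Modify $f$ outside $[0,1]$ so that $f_u$ is bounded and
$$f_u\le-\mu<0\quad\text{for }u\le2\delta_0\text{ and for }u\ge1-2\delta_0,$$
with some $\delta_0\in(0,\frac18)$. Write $\mathcal J[w]=w_t-\mathcal Lw-f(x,w)$.

Let $r_0\ge1$ bound the range of $\mathcal L$. The *collar* of an open set $\Omega$ consists of the points of $X\setminus\Omega$ within distance $r_0$ of $\Omega$. We freely use the comparison principle (with ordering at the initial time and on the collar), the strong maximum principle, and interior estimates. On the lattice, derivatives in the discrete variable are to be ignored.

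We record three consequences of the maximum principle. For small $\epsilon$, the function $\omega=\cosh(\epsilon t)\prod_i\cosh(\epsilon x_i)$ satisfies $(\partial_t-\mathcal L+\mu)\omega>0$, and so does its spatial factor.

**(M1)** *If $z$ is bounded below by a polynomial on $\mathbb R\times X$, and $(\partial_t-\mathcal L+\mu)z\ge0$ wherever $z<0$, then $z\ge0$.* Indeed, $z+\gamma\omega$ cannot have a negative minimum for $\gamma>0$.

**(M2)** *Let $v,w$ be bounded entire solutions. If $w\le\delta_0$ or $v\ge1-\delta_0$ at each point where $v<w$, then $v\ge w$.* Apply (M1) to $v-w$.

**(M3)** *If a solution satisfies $0\le v\le\delta_0$ on $[t-L,t]\times B(x,L)$, then $v(t,x)\le Ce^{-\nu L}$. The same holds for $1-v$.* Compare $v(t',y)$ with $e^{-\mu(t'-t+L)}+Ce^{-\nu L}\prod_i\cosh(\epsilon(y_i-x_i))$.

Let $Z=\mathbb R\times(X/\Lambda)$. Let $\mathcal B$ be the space of smooth functions on $Z$ whose $C^j$ norms $\|\cdot\|_j$ are all finite. Given $p$ and $H>0$, we identify a function $V(\tau,x)$ on $Z$ with its *lift* $V(Ht-p\cdot x,x)$. Then $\partial_t-\mathcal L$ becomes $H\partial_\tau-\mathcal L_p$, where
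$$\mathcal L_pV(\tau,x)=\mathcal L_y\big[V(\tau-p\cdot(y-x),y)\big]_{y=x}.$$
The operators $\mathcal L_p$ on $\mathcal B$ depend smoothly on $p$. By interior estimates, fronts belong to $\mathcal B$, with bounds that are locally uniform in $(p,H)$.

**Lemma 1.** *Let $U$ be a front for $(p,H)$.*

*(a) A solution $V\not\equiv0$ on $Z$ with $0\le V\le1$, and $V\le\delta_0$ for $\tau\le0$, is a translate of $U$.*

*(b) Let $0\le v\le1$ be an entire solution, with $v\le\delta_0$ for $t\le T(x)-C$ and $v\ge1-\delta_0$ for $t\ge T(x)+C$. Suppose that*
$$\sup_x|T(x+k)-T(x)-p\cdot k/H|$$
*is locally bounded in $k$ and is $o(|k|)$ as $|k|\to\infty$. Then $v$ is a time translate of the front.*

*(c) $U_\tau>0$.*

*Proof.* (a) By (M2), $U(\cdot+s)\ge V$ holds everywhere as soon as it holds on the set $\{\tau\ge0,\ U(\tau+s,x)\le1-\delta_0\}$. This set is empty for large $s$, and stays in a compact set when $s$ is bounded below. So at the least admissible $s$ the two functions touch. Hence they coincide.

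(b) Fix $k\in\Lambda$ and put $w(t,x)=v(t+p\cdot k/H,x+k)$. By (M2) there is a least $s^*$ such that $v(\cdot+s,\cdot)\ge w$ for all $s\ge s^*$. The infimum of $v(\cdot+s^*,\cdot)-w$ on some strip $|t-T(x)|\le C'$ is zero. Otherwise (M2) and the bound on $v_t$ would let us lower $s^*$.

Recentre along a minimizing sequence. By the strong maximum principle and forward uniqueness, the limit $v_\infty$ is invariant under translation by $(p\cdot k/H-s^*,k)$. On the other hand, for some $y$ and all $j$, the function $v_\infty(\cdot,y+jk)$ passes from below $\delta_0$ to above $1-\delta_0$ at time $jp\cdot k/H+o(j)+O(1)$. Hence $s^*=0$.

Using $k$ and $-k$, we see that $v$ is a lift from $Z$. Now (a) applies after a shift.

(c) The case $k=0$ gives $U_\tau\ge0$. The strong maximum principle makes this strict. ∎

Choose $B_0$ so that $U\notin[\delta_0,1-\delta_0]$ for $|\tau|\ge B_0$. By (c) there is $K_0$ with
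$$K_0U_\tau-f_u(x,U+h)\ge\mu\qquad\text{for }|h|\le\delta_0.\tag{3}$$

**Lemma 2.** *The pair $(U(\cdot;p),H(p))\in\mathcal B\times\mathbb R$ is unique and continuous in $p$.*

*Proof.* By (3), the functions $U((H(p)\pm K_0\varepsilon)t-p'\cdot x\pm s,x;p)\pm\varepsilon$ are a super- and a subsolution whenever $C|p-p'|\le\varepsilon\le\delta_0$. For large $s$ they enclose any given front for $p'$ at $t=0$. Hence $|H(p')-H(p)|\le K_0\varepsilon$. So the speed is unique and continuous, and the profile is unique by Lemma 1.

Let $p_n\to p$, and translate the profiles so that their maximum on $\{\tau=0\}$ is $\delta_0$. By Lemma 1(a), any local limit is a translate of $U(\cdot;p)$. Monotonicity makes the convergence uniform, and interpolation gives convergence in $\mathcal B$. Since $U_\tau>0$, the normalized profiles also converge. ∎

In particular, $B_0$ and $K_0$ can be chosen locally uniformly in $p$. Put
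$$\mathcal M_p=H(p)\partial_\tau-\mathcal L_p-f_u(x,U),\qquad \mathcal T_p(V,\lambda)=\mathcal M_pV+\lambda U_\tau .$$

**Lemma 3.** *For each $F\in\mathcal B$, the problem $\mathcal T_p(V,\lambda)=F$, $V(0,0)=0$ has a unique solution $(V,\lambda)=\mathcal G_pF$ in $\mathcal B\times\mathbb R$. Moreover $\|V\|_j+|\lambda|\le C_j\|F\|_j$, locally uniformly in $p$.*

*Proof.* *Uniqueness.* Let $F=0$, and change sign if necessary so that $\lambda\le0$. Put $a=\min_{|\tau|\le B_0}V/U_\tau$. Then $V\ge aU_\tau$ by (M1), and the strong maximum principle gives equality. Hence $\lambda=0$ and $V=0$.

*Existence.* Write $-f_u(x,U)=b-g$, where $b\ge\mu$ and $g\ge0$ is smooth with compact support in $Z$. Solving from $t=-\infty$ defines a bounded positive operator $\mathcal S=(H\partial_\tau-\mathcal L_p+b)^{-1}$ on $C_b(Z)$. By (M1), $\mathcal Sg\le Ce^{-\nu|\tau|}$ for small $\nu$. Together with interior estimates, this shows that $V\mapsto\mathcal S(gV)$ is compact. The map
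$$(V,\lambda)\mapsto\big(V-\mathcal S(gV)+\lambda\mathcal SU_\tau,\ V(0,0)\big)$$
is therefore an injective compact perturbation of the identity, so it is onto.

*Estimates.* Differentiating the equation gives $\|V\|_j\le C_j(\|F\|_j+\|V\|_0+|\lambda|)$. In the PDE case this uses the interior $W^{2,1}_q$ estimates. Also, by (M1),
$$\|V\|_0\le C\Big(\sup_{|\tau|\le B_0}|V|+|\lambda|+\|F\|_0\Big).$$
So a sequence with $p_n\to p$, $\|F_n\|_0\to0$ and $\|V_n\|_0+|\lambda_n|=1$ would have a nonzero local limit solving the homogeneous problem. This contradicts uniqueness. ∎

**Lemma 4.** *The map $p\mapsto(U,H)\in\mathcal B\times\mathbb R$ is $C^\infty$.*

For a class of PDEs, $C^2$ dependence is due to Guo [7].

*Proof.* Let $\Delta U$ and $\Delta H$ be the increments from $p$ to $p'$. Subtracting the two profile equations gives
$$\mathcal T_p(\Delta U,\Delta H)=(\mathcal L_{p'}-\mathcal L_p)U(\cdot;p')-\Delta H\,\partial_\tau\Delta U+O(\|\Delta U\|_j^2)$$
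in each $C^j$. By Lemmas 2 and 3, the last two terms can be absorbed. So the map is differentiable, and
$$\partial_p(U,H)=\mathcal G_p[(\partial_p\mathcal L_p)U].\tag{4}$$
For a family $F_p\in\mathcal B$, the family $Y_p=\mathcal G_pF_p$ satisfies
$$Y_{p'}-Y_p=\mathcal G_{p'}\big[F_{p'}-F_p-(\mathcal T_{p'}-\mathcal T_p)Y_p\big].$$
Hence $Y$ is continuous if $F$ is. If $F,U,H$ are $C^1$, then $\partial Y=\mathcal G_p[\partial F-(\partial\mathcal T)Y]$. By induction, $Y$ is $C^n$ whenever $F,U,H$ are. Now bootstrap in (4). ∎

We also need decay in $\tau$. Let $V$ be bounded, $b\ge\mu$ and $\nu$ small. Comparison with exponentials through (M1) shows that, on either half-cylinder $\pm\tau\ge B_0$,
$$(H\partial_\tau-\mathcal L_p+b)V=O(e^{-\nu|\tau|})\quad\Longrightarrow\quad V=O(e^{-\nu|\tau|}).\tag{5}$$
So $U$ approaches its limits exponentially. By interpolation, all its derivatives in $(\tau,x,p)$ decay exponentially, locally uniformly in $p$.

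## 3. Curved fronts

### 3.1 The cell problem

For a symmetric matrix $M$, and with $h=y-x$, define
$$F[M](\tau,x;p)=\mathcal L_y\Big\{\big[(Mh)\cdot\partial_pU-\tfrac12(h\cdot Mh)U_\tau\big](\tau-p\cdot h,y;p)\Big\}_{y=x}.\tag{6}$$
Lemma 3 gives a corrector $\Psi[M]$ and a symmetric matrix $A(p)$, both smooth in $p$, such that
$$\mathcal M_p\Psi[M]=F[M]+(A(p):M)\,U_\tau,\qquad \Psi[M](0,0)=0.\tag{7}$$
By (5) and interpolation, $\Psi$ and its derivatives decay exponentially in $\tau$.

The next lemma replaces the transverse spectral hypothesis made in [9, 10, 13].

**Lemma 5.** *If $\eta\ne0$ and $\eta\cdot\nabla H(p)=0$, then $A(p)[\eta,\eta]>0$.*

*Proof.* Let $\mathcal N=\partial_t-\mathcal L-f_u(x,U)$ on $\mathbb R\times X$. Put $V=\eta\cdot\partial_pU$ and $\phi_a=\eta\cdot x+a$. Using lifts, define
$$v_a=-\tfrac12\phi_a^2U_\tau+\phi_aV+\Psi[\eta\otimes\eta].$$
Differentiating the fronts in $t$ and in $p$ shows that $\partial_av_a=V-\phi_aU_\tau$ is annihilated by $\mathcal N$. So $\mathcal Nv_a$ does not depend on $a$. Evaluate it at $x$ with $a=-\eta\cdot x$. By (6) and (7),
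$$\mathcal Nv_a=A[\eta,\eta]\,U_\tau .$$

Suppose that $A[\eta,\eta]\le0$. The ratio $v_a/U_\tau$ attains a maximum $m$ over all $a$ and all points with $|\tau|\le B_0$. Fix a maximizing $a$. Then $mU_\tau-v_a\ge0$ everywhere by (M1). By the strong maximum principle, it vanishes for all $t\le t_0$, for some $t_0$.

But $\eta$ is not parallel to $p$, since $p\cdot\nabla H=H>0$. So $\phi_a$ is unbounded on $\{\tau=0,\ t\le t_0\}$, and therefore $mU_\tau-v_a$ is unbounded there. This is a contradiction. ∎

### 3.2 Geometry

By the definition of $\rho$,
$$p\cdot x\le H(p)\rho(x)\quad\text{for all }p,x.\tag{8}$$
At a maximizer $p$ for $x$ we have $\nabla H(p)=x/\rho(x)$. The maximizer is nondegenerate exactly when it is a regular point of the Gauss map of $\Sigma$. It is unique exactly when the convex function $\rho$ is differentiable at $x$.

By the theorems of Sard and Rademacher, almost every direction is regular. By the inverse function theorem, the regular set is open and $\rho$ is smooth on it, with maximizer $\nabla\rho$. Differentiating $\nabla H(\nabla\rho)=x/\rho$ gives
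$$\rho\,D^2H\,D^2\rho=I-(x/\rho)\otimes\nabla\rho .$$
So $D^2\rho\ge0$ has range $x^\perp$, and $\kappa>0$ by Lemma 5. This proves the first sentence of Theorem 1.

For $d=2$, taking traces gives
$$\kappa=A[\eta,\eta]\big/D^2H[\eta,\eta],\qquad 0\ne\eta\perp x.\tag{9}$$
The same identities hold for the branches $\rho_i$.

*Example.* Consider the equation of [12] in the horizontal direction. By symmetry $\partial_{p_2}U=0$, so $F[e_2\otimes e_2]=-U_\tau$ and $A[e_2,e_2]=1$. If this direction is regular, the front on the axis is therefore at
$$ct-\frac{\log t}{c+\partial_\theta^2c}+\text{const}+o(1).$$

### 3.3 Barriers

Let $P=\{p:\frac12\min_\Sigma|\cdot|\le|p|\le2\max_\Sigma|\cdot|\}$. For a smooth "arrival time" $T(x)$ with $\nabla T\in P$, put
$$w_T(t,x)=\big(U+\Psi[D^2T(x)]\big)\big(t-T(x),x;\nabla T(x)\big),$$
$$\mathcal E[T]=1-H(\nabla T)+A(\nabla T):D^2T,$$
$$\mathcal R[T](x)=|1-H(\nabla T)|\,|D^2T|+\sup_{B(x,r_0)}\big(|D^2T|^2+|D^3T|+|D^4T|\big).$$

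**Lemma 6.** *Where $\mathcal R[T]$ is small,*
$$\mathcal J[w_T]=\mathcal E[T]\,U_\tau+O(\mathcal R[T]).\tag{10}$$
*Consequently there are $K\ge1$ and $\varepsilon_0\in(0,\delta_0/2)$ with the following property. If a function $q(x)>0$ satisfies*
$$K\big(\mathcal R[T]+|\mathcal Lq|\big)\le q\le\varepsilon_0,\qquad \pm\mathcal E[T]\ge Kq\tag{11}$$
*at a point $x$, then $\pm\mathcal J[w_T\pm q]\ge0$ at $x$ for all $t$.*

*Proof.* Freeze $p=\nabla T(x)$ and $M=D^2T(x)$. Taylor expansion of $T$ and $\nabla T$ about $x$ (the chain rule in the PDE case) gives
$$\mathcal Lw_T=\mathcal L_pU+F[M]+\mathcal L_p\Psi[M]+O(\mathcal R).$$
Also $f(x,w_T)=f(x,U)+f_u\Psi[M]+O(|M|^2)$. Therefore
$$\mathcal J[w_T]=(1-H)(U_\tau+\Psi_\tau[M])+\mathcal M_p\Psi[M]-F[M]+O(\mathcal R),$$
and (7) gives (10). Under (11), for some $|h|\le\delta_0$,
$$\pm\mathcal J[w_T\pm q]\ge q\big(KU_\tau-f_u(x,U+h)\big)-Cq/K.$$
By (3), this is nonnegative when $K$ is large. ∎

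Adding a constant to $T$ does not affect (11).

**Lemma 7.** *Let $\varepsilon,\gamma>0$. If $p,p'\in P$ and $|p-p'|+|M|$ is small enough, then for all $\tau$ and $x$,*
$$\pm\big[(U+\Psi[M])(\tau\pm\varepsilon,x;p')-U(\tau,x;p)\big]\ge-\gamma\big(|p-p'|+|M|\big).$$
*In particular, $w_T\ge-o(|D^2T|)$ as $D^2T\to0$.*

*Proof.* For large $|\tau|$, the functions $\partial_pU$ and $\Psi$ are small, and $U$ is increasing. For bounded $\tau$, the shift by $\varepsilon$ gains a fixed positive amount. ∎

## 4. Proof of Theorem 4

**Upper bound.** For $p\in\Sigma$ put $m=p\cdot x$. On $\{m>D\}$ take
$$T=m+2K/m-S,\qquad q=m^{-2}.$$
Then $\mathcal E[T]=2Km^{-2}+O(m^{-3})$, while $\mathcal R[T]$, $|\mathcal Lq|$ and $|D^2T|$ are $O(m^{-3})$. For large $D$, the function $w_T+q$ is a positive supersolution, and $u_0=0$ on the half-space. For large $S$, it exceeds $1$ on the collar for all $t\ge0$. Hence $u\le Ce^{\nu(t-m)}+2m^{-2}$, uniformly in $p$. Now take $p$ to be a maximizer for $x$.

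**Lower bound.** Let $\varphi$ be a smooth probability density supported in the unit ball. Put
$$T(x)=\int\rho(x+\sqrt r\,y)\varphi(y)\,dy+C_2\sqrt r+S,\qquad q=C_1r^{-1/2}.$$
Since $\rho$ is Lipschitz, differentiating the kernel gives $|D^jT|\le Cr^{-1/2}$ for $j=2,3,4$. Euler's identity for $\rho$ gives
$$x\cdot\nabla T\ge\rho+(C_2/2-C)\sqrt r .$$
For $r\ge R(C_2)$, the constant $C$ is independent of $C_2$, and $\nabla T\in P$. By (8),
$$\mathcal E[T]\le(C-C_2/C)r^{-1/2},\qquad \mathcal R[T]\le Cr^{-1/2}.$$

Choose $C_1$, then $C_2$, then $R$ large. Then $w_T-q$ is a subsolution on $\{r>R\}$, and $w_T-q\le U-q/2$.

By invasion, $u\ge1-q/2$ on the collar after some time $t_0$. By the exponential decay of $U$, we have $w_T-q\le0$ for $t\le t_0$ once $S$ is large. So $u\ge w_T-q$, which proves (a).

**Large plateaus invade.** Take $T=\frac32r\max_\Sigma|p|-S$ and the constant $q=\min(\varepsilon_0,\frac1{4K})$. Then $w_T-q\le1-q/2$ is a subsolution for $r\ge R$, if $R$ is large. Glue it to the strict subsolution $1-q$ with a cutoff on $R\le r\le R+1$. For large $S$ and $t\ge0$, the two functions are arbitrarily close near this annulus, together with their derivatives. So the result is a global subsolution, and it is initially negative outside a ball.

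Put $\delta_1=q/2$. By comparison and (M3), the datum $(1-\delta_1)\mathbf 1_{B(0,R_0)}$ invades for some $R_0$.

**Proof of (b).** Let $p$ be a degenerate maximizer for $e$. Choose $0\ne\eta\perp e$ with $D^2H(p)[\eta,\eta]=0$. By Lemma 5, we can scale $\eta$ so that $A(p)[\eta,\eta]=2M$, for any given $M>0$.

Put $m=p\cdot x$, $\xi=\eta\cdot x/m$ and $\tilde\rho=m(1+\xi^2/2)$. Then
$$\nabla\tilde\rho=(1-\xi^2/2)p+\xi\eta,\qquad D^2\tilde\rho=(\eta-\xi p)^{\otimes2}/m.$$
Also $H(\lambda p+\xi\eta)=\lambda+O(|\xi|^3)$ for $\lambda$ near $1$.

On the wedge $\{|\xi|<\delta,\ m>D\}$ take $T=\tilde\rho+M\log m-S$ and $q=M/(2Km)$. For small $\delta$ and large $D$,
$$\mathcal E[T]\ge\frac{\xi^2}4+\frac M{2m},\qquad \mathcal R[T]+|\mathcal Lq|\le C\Big(\frac{\delta^2}m+\frac1{m^2}\Big).$$
So (11) holds. By Lemma 7, $w_T+q\ge q/2$.

On the part of the collar where $|\xi|\ge\delta$, (8) gives $\tilde\rho=x\cdot\nabla\tilde\rho\le(1-\delta^2/4)\rho$. Hence $\rho-T\ge c'm$ there, with $c'>0$. At each time, either $t\ge T+c'm/2$ and $w_T+q\ge1$, or else $u\le q/2$ by (a). On the rest of the collar, $w_T+q\ge1$ for large $S$.

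So $u\le w_T+q$ in the wedge. Near the ray we have $T=\rho+M\log r+O(1)$, and $M$ is arbitrary. ∎

## 5. Proof of Theorem 1

### 5.1 Barriers in a cone

Fix a unit vector $e$ and a small $\delta>0$. Put
$$z(x)=\frac{x}{x\cdot e}-e\in e^\perp,\qquad \mathcal C_\delta=\{x\cdot e>0,\ |z|<\delta\}.$$
Let $\zeta(z)\in[0,1]$ be smooth, equal to $0$ for $|z|\le\delta/2$ and to $1$ for $|z|\ge3\delta/4$.

We use two parameters: first $D$ is chosen large, and then $R$ is chosen large depending on $D$. Put
$$m=r-R,\qquad\Omega=\mathcal C_\delta\cap\{m>D\}.$$
The collar of $\Omega$ consists of the *side*, where $|z|\ge\delta$, and the *base*, where $m\le D$. With $c_0=\frac12\min(r/\rho)$ and $K_1=24K/c_0$, define
$$\beta=\zeta^2r^{2/3}-K_1m^{-1/8},\qquad q_1=\zeta^2r^{-2/5}+m^{-9/8}.$$

**Lemma 8.** *Suppose that $\nabla T$ stays in a fixed compact subset of the interior of $P$, and that $|D^2T|\le C/D$. On $\operatorname{supp}\zeta$, suppose also that $|\nabla T-\nabla\rho|\le Cm^{-1/2}$ and $|D^2T|\le C/m$. Then, as $D\to\infty$, uniformly in $R$ and in $m\ge D/2$,*
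$$\mathcal R[T\mp\beta]+|\mathcal Lq_1|\le2\mathcal R[T]+o(q_1),\qquad \mathcal E[T\mp\beta]-\mathcal E[T]=o(1).$$
*For large $D$, wherever $\nabla H(\nabla T)\cdot\hat x\ge c_0$, we also have*
$$\pm\big(\mathcal E[T\mp\beta]-\mathcal E[T]\big)\ge2Kq_1 .$$

*Proof.* Direct differentiation gives
$$|\nabla\beta|\le C(\zeta r^{-1/3}+m^{-9/8}),\qquad |D^j\beta|\le C(r^{-4/3}+m^{-17/8})\quad(j=2,3,4),$$
and $|\mathcal Lq_1|\le Cm^{-4/3}$. Hence
$$|\nabla\beta|^2+|\nabla\beta||D^2T|+\sum_{j=2}^4|D^j\beta|\le C\big(\zeta^2r^{-2/3}+m^{-4/3}+m^{-9/8}/D\big)=o(q_1).$$
This proves the first two claims. It also gives
$$\pm(\mathcal E[T\mp\beta]-\mathcal E[T])=\nabla H(\nabla T)\cdot\nabla\beta+o(q_1).$$
The vector $\nabla H(\nabla\rho)=x/\rho$ is radial, so the first term of $\beta$ contributes at least
$$\tfrac43c_0\zeta^2r^{-1/3}-C\zeta r^{-1/3}m^{-1/2}\ge c_0\zeta^2r^{-1/3}-Cm^{-4/3}.$$
The second term contributes at least $3Km^{-9/8}$. ∎

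**Lemma 9.** *For large $r$ and $|D^2T|\le1$, the inequality $\pm(w_T\pm q-u)\ge0$ holds at $x$ in each of the following cases.*

*(i) At $t=0$, if $T\ge\rho/2$ and $q\ge r^{-9/8}$.*

*(ii) For all $t\ge0$, if $\pm(\rho-T)\ge\frac12r^{2/3}$, $q\ge r^{-2/5}$ and $|\Psi[D^2T]|\le q/2$.*

*Proof.* (i) Here $u_0(x)=0$ and $w_T(0,x)$ is exponentially small in $r$.

(ii) Take the upper sign. If $t\ge\rho-\frac14r^{2/3}$, then $w_T+q\ge1$. Otherwise $u\le q/2\le w_T+q$ by Theorem 4(a).

Take the lower sign. If $t\le\rho+\frac14r^{2/3}$, then $w_T-q\le0$. Otherwise $u\ge1-q/2\ge w_T-q$ by Theorem 4(a). ∎

### 5.2 The phase is bounded

Let $e$ be regular, and choose $\delta$ so that all directions in $\overline{\mathcal C_{3\delta}}$ are regular. Put $T_\kappa=\rho+\kappa\log r$.

Since $\nabla H(\nabla\rho)=x/\rho$, the quantities $H(\nabla T_\kappa)-1$ and $A(\nabla T_\kappa):D^2T_\kappa$ both equal $\kappa/\rho+O(r^{-2}\log^2r)$. So $\mathcal E[T_\kappa]$ and $\mathcal R[T_\kappa]$ are $O(r^{-2}\log^2r)$.

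By Lemma 8, the phases $T_\kappa\mp(\beta+R^{2/3})$ satisfy (11) with $q=q_1$. Their Hessians are $O(r^{-1}+m^{-17/8})$, which is $o(q_1)$ on the collar. Lemma 9 gives the ordering at $t=0$ and on the whole collar. By comparison, as $r\to\infty$ in $\mathcal C_{\delta/2}$,
$$U(t-T_\kappa-C,x;\nabla\rho)-o(1)\le u\le U(t-T_\kappa+C,x;\nabla\rho)+o(1),\tag{12}$$
uniformly in $t\ge0$. By compactness, (12) holds on every compact set of regular directions.

Define $\sigma(x)$ by
$$u(T_\kappa(x),x)=U(-\sigma(x),x;\nabla\rho(x)).$$
By (12), $\sigma$ is bounded for large $r$.

Let $k_n\in\Lambda$ tend to infinity within such a set of directions, with $\nabla\rho(k_n)\to p$. By (12) and Lemma 1(b), every limit of $u(T_\kappa(k_n)+t,k_n+x)$ has the form $U(t-p\cdot x-s,x;p)$. Along the same subsequence, $\sigma(k_n+\cdot)\to s$ locally uniformly. Large values of $|t-T_\kappa|$ are controlled by (12). Hence, as $r\to\infty$,
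$$\sup_{t\ge0}|u-U(t-T_\kappa-\sigma,x;\nabla\rho)|\to0,\qquad \operatorname*{osc}_{B(x,L)}\sigma\to0\ \text{ for each }L.\tag{13}$$

### 5.3 The phase converges

Let $\underline\sigma$ and $\overline\sigma$ be the lower and upper limits of $\sigma(x)$ as $r\to\infty$ and $\hat x\to e$. It suffices to prove $\underline\sigma=\overline\sigma$ for every regular $e$. This gives both the continuity of the limit $\sigma_\infty$ and locally uniform convergence.

The idea is to restart the barriers at radius $R$, using two exponential averages of $\sigma$ with respect to the same probability measure.

**A heat equation in the angular variable.** The matrix
$$\mathsf a_{ij}(z)=\rho\,r\,A(\nabla\rho)[\nabla z_i,\nabla z_j]$$
depends only on $z$. It is positive definite by Lemma 5, because the $\nabla z_i$ form a basis of $x^\perp$. Extend it from $|z|\le2\delta$ to a smooth uniformly elliptic matrix on $e^\perp$ which is constant outside a compact set.

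Let $Q_s$ be the Markov semigroup generated by $\mathsf a:D_z^2$. We use two classical facts, valid for $0<s\le1$ [5]. The kernel of $Q_s$ has a Gaussian upper bound, and
$$|\partial_s^aD_z^bQ_sg|\le C_{ab}\,s^{-a-b/2}\|g\|_\infty .$$

For $|z|\le2\delta$, let $\sigma_R(z)$ be the value of $\sigma$ at a point of $X$ nearest to the point with radius $R$ and coordinate $z$. Put $\sigma_R=0$ elsewhere. For a constant $N$, define
$$\Theta^\pm(s,z)=\mp\frac1N\log Q_s\big(e^{\mp N\sigma_R}\big)(z).$$
These functions obey derivative bounds of the same form, uniformly in $R$, and
$$\pm\big(\mathsf a:D_z^2\Theta^\pm-\Theta^\pm_s\big)=N\,\mathsf a[\nabla_z\Theta^\pm,\nabla_z\Theta^\pm].\tag{14}$$

**The barriers.** Set $s=1/R-1/r$ and $\theta^\pm(x)=(1-\zeta)\Theta^\pm(s,z)$. Since $r^2s\ge m$, we have
$$|D^js|/s\le Cm^{-j},\qquad |D^jz|/\sqrt s\le Cm^{1/2-j}.$$
The chain rule now gives $|D^j\theta^\pm|\le Cm^{-j/2}$ for $j\le4$. More precisely,
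$$\nabla\theta^\pm=(1-\zeta)\Theta^\pm_i\nabla z_i+O(m^{-1}),$$
$$D^2\theta^\pm=(1-\zeta)\Theta^\pm_{ij}\nabla z_i\otimes\nabla z_j+O(m^{-3/2}),$$
and $x\cdot\nabla\theta^\pm=(1-\zeta)\Theta_s^\pm/r$. Inserting these into $\mathcal E$ and using (14), we obtain
$$\pm\mathcal E[T_\kappa+\theta^\pm]\ge(c_1N-C_1)|\nabla\theta^\pm|^2-Cm^{-3/2},\qquad \mathcal R[T_\kappa+\theta^\pm]\le Cm^{-3/2}.$$
Here $c_1>0$ comes from the ellipticity of $\mathsf a$, and $C_1$ comes from $D^2H$. Neither depends on $N$. Fix $N>C_1/c_1$.

Let $\varepsilon>0$ and put
$$T^\pm=T_\kappa+\theta^\pm\mp(\beta+3\varepsilon).$$
By Lemmas 6 and 8, $w_{T^\pm}\pm q_1$ are a super- and a subsolution in $\Omega$ for large $D$. Lemma 9 gives the ordering with $u$ at $t=0$ and on the side, where $\theta^\pm=0$.

**The base.** Keep $D$ fixed and let $R\to\infty$. Near the base we have $s=O(DR^{-2})$. The Gaussian bound and (13) then show that $\Theta^\pm(s,z)-\sigma(x)\to0$, uniformly on unit balls about base points $x$. Third derivatives are bounded, so $\nabla\theta^\pm$ and $D^2\theta^\pm$ tend to $0$ on the base.

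Moreover $|\theta^\pm-\Theta^\pm|\le C\zeta\le\zeta^2r^{2/3}+o(1)$. Hence, for large $D$ and then large $R$, on the base we have
$$\pm(T_\kappa+\sigma-T^\pm)\ge\varepsilon,\qquad |\nabla T^\pm-\nabla\rho|+|D^2T^\pm|\le C_2m^{-9/8},$$
where $C_2$ depends only on $K_1$. Lemma 7 with $\gamma=1/(2C_2)$ gives, for large $D$,
$$\pm\big[w_{T^\pm}\pm q_1-U(t-T_\kappa-\sigma,x;\nabla\rho)\big]\ge\tfrac12D^{-9/8}.$$
By (13), the ordering with $u$ therefore holds on the base for all large $R$.

**Conclusion.** The barriers enclose $u$ in $\Omega$. Evaluate at $t=T_\kappa(x)$, and let $r\to\infty$ and $\hat x\to e$ with $R$ fixed. For all large $R$ we obtain
$$\Theta^+(1/R,0)-3\varepsilon\le\underline\sigma\le\overline\sigma\le\Theta^-(1/R,0)+3\varepsilon.\tag{15}$$

Let $\pi_R$ be the law of $\sigma_R$ under the probability measure $Q_{1/R}(0,dz)$. That measure concentrates at $z=0$. So along a subsequence, $\pi_R$ converges to a probability measure $\pi$ supported in $[\underline\sigma,\overline\sigma]$.

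Let $R\to\infty$ and then $\varepsilon\to0$ in (15). This gives
$$\int e^{-Na}\,d\pi(a)\ge e^{-N\underline\sigma},\qquad \int e^{Na}\,d\pi(a)\ge e^{N\overline\sigma}.$$
The first inequality forces $\pi$ to be the point mass at $\underline\sigma$. The second forces it to be the point mass at $\overline\sigma$. Hence $\underline\sigma=\overline\sigma$. ∎

## 6. Proof of Theorem 2

We keep the notation of §5.1, with $\delta$ small. Put
$$\eta=p_1-p_0\perp e,\qquad p_\ell=p_0+\ell\eta,\qquad h(\ell)=H(p_\ell)-1,\qquad a(\ell)=A(p_\ell)[\eta,\eta].$$
There are only two maximizers, so (8) gives $h>0$ on $(0,1)$. By (9) and Lemma 5,
$$h(\ell)=a(0)\ell^2/\alpha_0+O(\ell^3),\qquad a(0)>0,\tag{16}$$
and symmetrically at $\ell=1$.

Write $Y=T_1-T_0$ and $\lambda=(\log r)/r$. Since $|\rho_1-\rho_0|\asymp r|z|$, we have $|z|\le C(|Y|/r+\lambda)$.

### 6.1 Reduction to one variable

Consider $T=T_0+\Phi(Y)$ for $Y$ in a half-line $(-\infty,Y_1]$, and put $\ell=\Phi'(Y)$. Suppose that
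$$0<\ell<1,\quad \ell\asymp(1+|Y|)^{-1},\quad \alpha_0+\ell Y=O(\ell^{1/2}),\quad \Phi^{(j)}=O(\ell^j)\ \ (j=2,3,4).\tag{17}$$
In this subsection, implicit constants may depend on $\Phi$.

We have $\nabla Y=\eta+O(|z|+\lambda)$, $x\cdot\nabla Y=Y+O(\log r)$ and $\ell|z|=O(\lambda)$. So $\omega=\nabla T-\nabla\rho_0$ satisfies
$$\omega=\ell\eta+O(\lambda),\qquad x\cdot\omega=\kappa_0+O(\ell^{1/2}\log r).$$
Also $D^2T=D^2\rho_0+\Phi''\,\eta\otimes\eta+O(\ell\lambda)$.

The Taylor remainder $H(p+\omega)-H(p)-\nabla H(p)\cdot\omega$ has $p$-derivative $O(|\omega|^2)$ and $\omega$-derivative $O(|\omega|)$. At $(p_0,\ell\eta)$ it equals $h(\ell)$. Therefore
$$H(\nabla T)=1+x\cdot\omega/\rho_0+h(\ell)+O(\ell\lambda+\lambda^2).$$
Since $\ell\gtrsim1/r$, we conclude that
$$\mathcal E[T]=a(\ell)\Phi''-h(\ell)+O(\ell^{1/2}\lambda),\tag{18}$$
$$\mathcal R[T]\le C_*\sup\big(\ell^2|\Phi''|+|\Phi''|^2+|\Phi'''|+|\Phi''''|\big)+O(\ell^{1/2}\lambda).\tag{19}$$
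Here $C_*$ does not depend on $\Phi$, and the supremum is over a bounded neighbourhood of $Y$.

By Young's inequality, $\ell^{1/2}\lambda=o(\ell^{5/2}+r^{-9/8})$ as $r\to\infty$. In both constructions below, these error terms are therefore negligible compared with $q$ once $R$ is large.

### 6.2 The subsolution

Take
$$\Phi(Y)=\max_{0<\ell<1}\Big\{\ell Y+\alpha_0\log\ell+\alpha_1\log(1-\ell)+4D\big(\sqrt\ell+\sqrt{1-\ell}\big)\Big\}.$$
The maximizing $\ell$ equals $\Phi'(Y)$. The phase $T=T_0+\Phi(Y)$ is symmetric under exchanging the indices $0$ and $1$.

The equation for the maximizing $\ell$ gives (17) on $\{\ell\le2/3\}$. It also gives $T=T_*+O(1)$ for fixed $D$, and $\Phi''=b(\ell)$ with
$$\frac1{b(\ell)}=\frac{\alpha_0}{\ell^2}+\frac{\alpha_1}{(1-\ell)^2}+\frac D{\ell^{3/2}}+\frac D{(1-\ell)^{3/2}}.$$

Put $n=\ell(1-\ell)$. Near $\ell=0$, use (16) and $b\le\ell^2/(\alpha_0+\sqrt\ell)$, and argue symmetrically near $\ell=1$. In between, use $h>0$ and $b\le1/D$. For all large $D$ this gives
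$$h-ab\ge c_1n^{5/2},$$
with $c_1>0$ independent of $D$.

Uniformly in $D$, we have $b\le C\min(n^2,n^{3/2}/D)$ and $|b^{(j)}|\le Cb/n^j$. Since $\Phi'''=bb'$ and $\Phi''''=b(bb')'$, the supremum in (19) is at most $Cn^{5/2}/D$. So is $|\mathcal L(n^{5/2})|$.

Take $q=c_2n^{5/2}+q_1$ with $c_2=\min(c_1/3K,\varepsilon_0)$. Where $n$ is below a small fixed constant, $\nabla H(\nabla T)\cdot\hat x\ge c_0$ and the last part of Lemma 8 applies. Elsewhere, the margin $c_1n^{5/2}$ absorbs both $q_1$ and the $o(1)$ change in $\mathcal E$. So $T^-=T+\beta+R^{2/3}$ satisfies (11) with the lower sign.

On the base, Young's inequality gives
$$|D^2T^-|\le C(n^{3/2}/D+D^{-2})=o(n^{5/2}+D^{-9/8})\quad\text{as }D\to\infty.$$
On the side, $|D^2T^-|\le C(r^{-1}+m^{-17/8})$. So Lemma 9 applies on the whole collar, and $u\ge w_{T^-}-q$ in $\Omega$.

### 6.3 The supersolution

Put $y_0=2D-Y$, $y_1=2D+Y$ and $k(y)=\frac14\min(\alpha_0,\alpha_1)\sqrt{D/y}$. Where $y_i>D/2$, define
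$$T^{(i)}=T_i-\alpha_i\log y_i-k(y_i)-\beta-R^{2/3},\qquad q^{(i)}=c_3k(y_i)y_i^{-2}+q_1,$$
and $\bar w_i=w_{T^{(i)}}+q^{(i)}$.

For $i=0$ and $y=y_0$, the function $\Phi=-\alpha_0\log y-k$ satisfies (17), with
$$\ell=\frac{\alpha_0-k/2}{y},\qquad \Phi''=\frac{\alpha_0-3k/4}{y^2}.$$
We have $k\le\alpha_0/2$ and $ky\gtrsim D$. So by (16), for large $D$,
$$a\Phi''-h=\frac{a(0)}{y^2}\Big(\frac k4-\frac{k^2}{4\alpha_0}\Big)+O(y^{-3})\ge\frac{a(0)k}{10y^2}.$$
The supremum in (19) and $|\mathcal L(ky^{-2})|$ are $O(y^{-3})$, uniformly in $D$. The case $i=1$ is symmetric.

For small $c_3$, Lemmas 6 and 8 show that each $\bar w_i$ is a supersolution where $y_i\ge D$. Also $|D^2T^{(i)}|\le CD^{-2}$ everywhere, and $|D^2T^{(i)}|\le C(r^{-1}+m^{-17/8})$ on the side. So Lemma 9 gives $\bar w_i\ge u$ at $t=0$ and on the collar of $\Omega$, wherever $\bar w_i$ is defined.

It remains to glue the two pieces. Where $D/2<y_0\le D$, we have
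$$T^{(1)}-T^{(0)}\ge D/2,\qquad q^{(0)}-q^{(1)}\ge c_4D^{-2}$$
with $c_4>0$. If $t-T^{(0)}\ge D/4$, then $\bar w_0>1$. Otherwise $\bar w_1\le q^{(1)}+Ce^{-\nu D/4}$, whereas Lemma 7 gives $\bar w_0\ge q^{(0)}-o(D^{-2})$. In both cases $\bar w_0>\min(1,\bar w_1)$. The same holds with the indices exchanged.

So $\min(1,\bar w_0,\bar w_1)$, with each term used where it is defined, is a generalized supersolution in $\Omega$. It therefore lies above $u$.

In $\mathcal C_{\delta/2}$ we have $T^-=T_*+O(1)$, and $T^{(i)}=T_*+O(1)$ where $T_i\ge T_{1-i}$. This proves Theorem 2 with $\varepsilon=\delta_0$. Since $T_*$ is Lipschitz, (M3) gives every smaller $\varepsilon$ in a smaller cone. Times $t\le\rho/2$ are covered by Theorem 4(a). ∎

## 7. Proof of Theorem 3

Now every $x\neq0$ has a unique maximizer. So every boundary point of the convex hull of $\Sigma$ lies in $\Sigma$, and $H\le1$ on this hull.

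Recall $\delta_1$ and $R_0$ from §4. Let $R_1$ be $R_0$ plus the diameter of a period cell. Define two arrival times:
$$t^-(x)=\inf\{t\ge1:u(t,x)\ge\delta_1\},$$
$$t^+(x)=\inf\{t\ge1:u(t,\cdot)\ge1-\delta_1\text{ on }B(x,R_1)\cap X\}.$$
Then $t^-\le t^+$, and $t^\pm=\rho+O(\sqrt{1+r})$ by Theorem 4(a).

Apply Theorem 4(a) also to the datum $(1-\delta_1)\mathbf 1_{B(0,R_0)}$, and use periodicity and comparison. This gives
$$t^+(x)\le t^+(y)+\rho(x-y)+C\sqrt{1+|x-y|},\tag{20}$$
and $u(t,x)\ge1-\delta_1$ for all $t\ge t^+(x)+C$.

**Step 1: a shrinking hole.** Let $\rho_L$ be the mollification of $\rho$ at scale $\sqrt L$. Its gradient lies in the convex hull of $\Sigma$. With (8) and the convexity of $\rho_L$, this gives
$$1-C\sqrt L/r\le H(\nabla\rho_L)\le1,\qquad |D^j\rho_L|\le CL^{-1/2}\quad(j=2,3,4).$$
Fix $x$. For $\lambda$ near $1$ and $t\le0$, put
$$T(y)=2L^{2/3}-\lambda\rho_L(x-y),\qquad \bar w=\chi\,w_T+q,\qquad q=C_1L^{-1/2}.$$
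Here $\chi$ is a smooth cutoff, equal to $0$ where $\rho_L(x-y)\le\frac12L^{2/3}$ and to $1$ where $\rho_L(x-y)\ge L^{2/3}$.

Near $\{\chi\ne1\}$, the function $\chi w_T$ and its derivatives are exponentially small, so $\mathcal J[\bar w]>0$ there. Choose $C_1$, then $C_2$, then $L$ large. Then $\bar w\ge3q/4$, and Lemma 6 gives:

- (i) If $\lambda=1-C_2L^{-1/2}$, then $\bar w$ is a supersolution.
- (ii) If $\lambda=1+L^{-1/2}$, then $\mathcal J[\bar w]>0$ wherever $|t-T|\ge B_0$.

**Step 2: $t^+-t^-$ is bounded.** Suppose not. Choose $x_n$ maximizing $t^+-t^-$, up to an error $1$, over the bounded set $\{t^-\le n\}$. Then $t^+(x_n)-t^-(x_n)\to\infty$ and $|x_n|\to\infty$. By this choice and (20), for every $y$,
$$t^-(y)\ge t^-(x_n)-\rho(x_n-y)-C\sqrt{1+|x_n-y|}.$$
Recentre at time $t^-(x_n)$ and at a point of $\Lambda$ near $x_n$. In the limit we obtain an entire solution $v$ and a point $x$ such that
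$$v(0,x)\ge\delta_1,\qquad v(t,y)\le\delta_1\ \text{ for }t\le-\rho(x-y)-C\sqrt{1+|x-y|}.\tag{21}$$
Moreover, $v(t,\cdot)\ge1-\delta_1/2$ never holds on a ball of radius $R_1$. Otherwise (20) would bound $t^+(x_n)-t^-(x_n)$.

Compare $v(t-S,y)$, for $S\ge0$, with the function $\bar w$ of (ii) on $\{t\le0\}$. We have $\bar w>1$ where $t-T\ge C_L$. In the remaining region, (21), (M3) and $\lambda>1$ show that $v(t-S,y)\le q/2$ once $|t|+S$ is large.

So $v(\cdot-S,\cdot)<\bar w$ outside a fixed compact set, and everywhere when $S$ is large. The inequality fails for $S=0$ at $(0,x)$. Hence, for some $S$, the two functions are ordered and touch. At a contact point $\mathcal J[\bar w]\le0$, so $|t-T|\le B_0$ there by (ii).

Let $L\to\infty$ and recentre at the contact points. The functions $\bar w$ converge to a front, because $H(\nabla T)\to1$ and $D^2T\to0$. By the strong maximum principle, the corresponding translates of $v$ converge to this front for $t\le0$. So $v\ge1-\delta_1/2$ on some ball of radius $R_1$, a contradiction.

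We conclude that $t^+\le t^-+C_0$.

**Step 3: one step backwards.** We claim that, for large $L\le t^+(x)/2$, there is $y$ with
$$t^+(y)\le t^+(x)-L,\qquad \rho(x-y)\le L+4L^{2/3}.\tag{22}$$
Suppose not, and put $t_1=t^-(x)-L-C_0$. By Step 2, $u(t,y)\le\delta_1$ for $1\le t\le t_1$ and $\rho(x-y)\le L+4L^{2/3}$. By (M3), $u(t_1,y)\le q/2$ for $\rho(x-y)\le L+3L^{2/3}$.

For all other $y$, the supersolution in (i) satisfies $\bar w(-L-C_0,y)\ge1$. Comparison gives $u(t^-(x),x)\le\bar w(0,x)=q<\delta_1$, which is false.

**Step 4: backward paths are straight.** Write $\bar a=a/\rho(a)$. We first show that
$$\rho(a)+\rho(b)-\rho(a+b)\ge c\,\rho(a)\,\big|\bar a-\overline{a+b}\big|^2\tag{23}$$
for a constant $c>0$. Let $p$ be the maximizer for $a+b$, so that $\nabla H(p)=\overline{a+b}$. The left side of (23) is at least $\rho(a)(1-p\cdot\bar a)$. By (8), for every vector $h$,
$$(p+h)\cdot\bar a\le H(p+h)\le1+\nabla H(p)\cdot h+C|h|^2 .$$
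Taking $h=(\bar a-\nabla H(p))/(2C)$ proves (23).

Fix a large $L$ and let $|x|\gg L$. Put $L_j=2^jL$, and let $J$ be the last index with $L_J\le t^+(x)/4$. Starting from $y_0=x$, obtain $y_{j+1}$ from $y_j$ by (22) at scale $L_j$. Inequality (20) keeps $t^+(y_j)\ge2L_j$, so this is possible for all $j\le J$.

Put $S_j=x-y_{j+1}$. By (20) and (22),
$$\rho(S_j)=L_0+\dots+L_j+O(L_j^{2/3}).$$
Apply (23) with $a=S_j$ and $b=y_{j+1}-y_{j+2}$. This gives $|\bar S_j-\bar S_{j+1}|\le CL_j^{-1/6}$.

Next apply (23) with $a=S_J$ and $b=y_{J+1}$, using $t^+=\rho+O(\sqrt{1+r})$ and $L_J\asymp|x|$. This gives $|\bar S_J-\bar x|\le CL_J^{-1/6}$. Summing,
$$|\bar S_0-\bar x|\le CL^{-1/6}.\tag{24}$$

**Step 5: conclusion.** For large $|k|$, take $L=|k|^{5/4}$. By (20), (22) and the convexity of $\rho$,
$$t^+(x+k)-t^+(x)\le\rho(S_0+k)-\rho(S_0)+CL^{2/3}\le\nabla\rho(S_0+k)\cdot k+C|k|^{5/6}.$$
A differentiable convex function has a continuous gradient. So (24) gives, for every direction $e$,
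$$\limsup_{r\to\infty,\ \hat x\to e}\big[t^+(x+k)-t^+(x)\big]\le\nabla\rho(e)\cdot k+o(|k|).\tag{25}$$

Let $v$ be a limit of $u(t_n+t,k_n+x)$. If $t_n-t^+(k_n)$ is unbounded, then Step 2 and (20) show that $v\le\delta_1$ everywhere or $v\ge1-\delta_1$ everywhere. By (M3), $v\equiv0$ or $v\equiv1$.

Otherwise $|k_n|\to\infty$, and we may assume $\hat k_n\to e$. Put
$$T(x)=\limsup_n\,[t^+(k_n+x)-t_n].$$
By Step 2, $v\le\delta_0$ for $t\le T-C$ and $v\ge1-\delta_0$ for $t\ge T+C$. By (20), and by (25) applied to $k$ and $-k$, the function $T$ satisfies the hypothesis of Lemma 1(b) with $p=\nabla\rho(e)$ and $H=1$. Hence $v$ is a time translate of that front. ∎
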